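\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ff}{\mathfrak F}
\newcommand{\ff}{\mathfrak f}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Pol}{\operatorname{Pol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

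\title{Infinite dimensional limit sets for locally forced\\ Navier--Stokes flows in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth, compactly supported, time-independent force on $\R^3$ and an open set of finite energy initial data for which the Navier--Stokes equations have global smooth solutions, almost all of them with an $\omega$-limit set of infinite Hausdorff dimension. In a bounded domain, invariant sets of the same regularity are always finite dimensional. In the whole space, the fluid far from the force keeps a record of the chaotic motion near it.
\end{abstract}

\section{Introduction and Setting}

The idea that a viscous fluid has only finitely many degrees of freedom once transients have died out goes back at least to Hopf \cite{hopf}. For fluid in a container it is a theorem. Following abstract results of Mallet-Paret \cite{MP}, the attractor of the two-dimensional Navier--Stokes equations was shown to have finite Hausdorff dimension \cite{FT,lady}. In three dimensions, Constantin, Foias and Temam \cite{CFT} proved the same for every invariant set that is bounded in $H^1$. These results are the main rigorous support for describing turbulence by finite dimensional dynamics.

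Less is known without the container. Extended systems that are active everywhere have infinite dimensional attractors \cite{BV,CE}, so the question is of interest for localized forces and flows of finite energy. Here the positive results rest on a spectral gap. The gap comes from the Poincar\'e inequality in channel-like domains \cite{abergel,babin,rosa}, or from an added friction term in the plane \cite{IPZ}. To our knowledge it has remained open whether the theorem of \cite{CFT} holds in $\R^3$, where there is no gap and the energy is nevertheless injected in a bounded region.

We show that it does not, even for a steady force. The failure can be seen in the limit set of a single solution, and it occurs for almost every initial condition in an open set.

Lower bounds on dimension are usually obtained by counting unstable directions (see e.g.\ \cite{KISZ}). Our argument uses a single expanding direction. It is known that the far field of a viscous flow is governed by time integrals of the momentum flux \cite{MS,BrV}. We show that an event which took place at time $-L$ can be recovered from the present state at a precision polynomial in $L$, and that arbitrarily many such events can be recovered per doubling of $L$. Most of the work goes into producing chaos with a steady, compactly supported force. (On the two-dimensional torus, chaotic solutions under steady forcing were found recently in \cite{chaos}.) We use a rigorous form of the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}, and the method of realizing vector fields on a space of neutral modes \cite{polacik,vakulenko}. ``Almost every'' refers to finite dimensional probes \cite{HSY,BY}. As in \cite{BY}, the passage to typical points rests on a distortion estimate along iterated transversals. The theorems of \cite{BY} assume quasi-compact derivatives, so we prove the estimate we need directly.

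\bigskip
We consider
\begin{equation}\label{NS}
\partial_tu+\dv(u\otimes u)+\nabla p=\Delta u+f,\qquad \dv u=0\qquad\text{on }\R^3 .
\end{equation}
Other viscosities are obtained by scaling. Write $\langle x\rangle=1+|x|$, and let $\Yc$ be the Banach space of continuous vector fields with norm $\sup\langle x\rangle^{7/4}|v(x)|$. Note that $\Yc\subset L^2\cap L^\infty$. The limit set $\omega(u_0)$ and the Hausdorff dimension $\dim_H$ are taken in $L^2$; stronger norms can only increase the dimension. An informal version of our main result follows.

\bigskip\noindent
{\bf Provisional Theorem.} {\it There is a time-independent $f\in C_c^\infty(\R^3;\R^3)$ such that, for all $u_0$ in an open set of divergence-free fields in $\Yc$, the solution of \eqref{NS} is global and $\omega(u_0)$ is a compact invariant set, bounded in every $H^k$. For almost every such $u_0$, $\dim_H\omega(u_0)=\infty$.}

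\bigskip
Section 2 contains preliminaries, and Section 3 the ingredients of the force. {\bf Theorem A}, a criterion for infinite dimension, is proved in Section 4. The Provisional Theorem is made precise as {\bf Theorem B} and proved in Section 5.

\section{Preliminaries}

\subsection{Stresses and the Stokes equation}

A \emph{stress} is a continuous field $F$ of $3\times3$ matrices, and $(\dv F)_i=\sum_j\partial_jF_{ij}$. Let $\Zc\subset L^1$ be the space of stresses with norm $\sup\langle x\rangle^{7/2}|F(x)|$. Thus $v\otimes w\in\Zc$ for $v,w\in\Yc$. One moment of the stress has a special role:
\[
\mm(F)=\int(F_{22}-F_{11})\,dx .
\]
With $\PP$ the Leray projection, define
\[
O_t=e^{t\Delta}\PP\dv,\qquad T_\la=\int_0^\infty e^{-\la t}O_t\,dt\quad(\Re\la\ge0),\qquad
\Tc F(t)=\int_0^\infty O_sF(t-s)\,ds .
\]
We write $L^\infty\Zc$ for $L^\infty(\R;\Zc)$, and likewise for $\Yc$. An operator on these spaces is \emph{causal} if its output up to time $t$ depends only on its input up to time $t$.

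\begin{lem}\label{lem:oseen}
\begin{itemize}
\item[(a)] $\|O_t\|_{\Zc\to\Yc}\lesssim\min\{t^{-1/2},t^{-9/8}\}$.
\item[(b)] On any fixed ball, $|O_tF|\lesssim t^{-9/4}\|F\|_\Zc$ for $t\ge1$.
\item[(c)] $\Tc:L^\infty\Zc\to L^\infty\Yc$ is bounded, and $v=\Tc F$ satisfies
\[
|v(t,x)-v(t',x')|\lesssim\|F\|\,(|x-x'|+|t-t'|^{1/2})^{5/6}.
\]
\end{itemize}
\end{lem}

\begin{proof}
$O_t$ is convolution with an odd kernel $K_t$, and $|\partial_t^j\nabla^iK_t(x)|\lesssim(|x|+\sqrt t)^{-4-i-2j}$; see \cite{LR}. In particular $\|K_t\|_{L^1}\lesssim t^{-1/2}$. Let $\|F\|_\Zc=1$ and $R=\langle x\rangle+\sqrt t$. Splitting $\int K_t(x-y)F(y)\,dy$ at $|y|=R/4$ gives $|O_tF(x)|\lesssim R^{-4}+t^{-1/2}R^{-7/2}$, which implies (a). As $K_t(0)=0$, we also have $|K_t(x-y)|\lesssim t^{-2}\min\{1,|x-y|/\sqrt t\}$, which implies (b). For (c), estimate the increments of $K_s$ in $L^1$ for $s\le1$ and in $L^\infty$ for $s\ge1$.
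\end{proof}

We will use the operator-valued Paley--Wiener theorem \cite{grip}: if $\mathsf k$ is a Bochner integrable function on $(0,\infty)$ with values in the bounded operators on a Banach space, and $I-\int_0^\infty e^{-\la t}\mathsf k(t)\,dt$ is invertible for all $\Re\la\ge0$, then $I-\mathsf k*$ has an inverse $I+\mathsf r*$ with $\mathsf r$ of the same class.

\subsection{Spherical harmonics}

Let $H_n$ be the space of real spherical harmonics of degree $n$ on $S^2$, and $\nabla_S$ the gradient on $S^2$. For $Y,Y'\in H_n$, let $Y\star Y'$ be the orthogonal projection of $YY'$ to $H_n$.

\begin{lem}\label{lem:harm}
\begin{itemize}
\item[(a)] Let $\{Y_i\}$ be a basis of $H_n$. If $\sum c_{ij}Y_iY_j$ and $\sum c_{ij}(\nabla_SY_i)Y_j$ vanish on $S^2$, then all $c_{ij}=0$.
\item[(b)] Given $N$, for all large even $n$ there are $Y_1,\dots,Y_N\in H_n$ such that the $Y_i$ and the $Y_i\star Y_j$, $i\le j$, together form a linearly independent set.
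\end{itemize}
\end{lem}

\begin{proof}
(a) The evaluations of these two expressions span an $SO(3)$-submodule of the complexified dual of $H_n\otimes H_n$. We must show it is the whole dual. In terms of weight vectors $y_{-n},\dots,y_n$, evaluation at the pole gives $y_0\otimes y_0$ and $y_1\otimes y_0$. Applying the lowering operator to the latter gives $y_1\otimes y_{-1}$ as well. On the basis $\{y_j\otimes y_{-j}\}$ of the zero weight space, the Casimir operator is tridiagonal with nonzero off-diagonal entries, so two consecutive basis vectors generate that space. Every irreducible summand meets the zero weight space, and the claim follows.

(b) Identify $H_n\otimes\mathbb C$ with binary forms of degree $2n$. The real structure is induced by the $SU(2)$-equivariant antilinear map $u\mapsto u^\dagger$ on linear forms. For even $n$ the product $\star$ is nonzero, since $\int_{-1}^1P_n^3>0$ for the Legendre polynomial $P_n$. By the Clebsch--Gordan formula an equivariant product is unique up to a scalar, so
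\[
u^{2n}\star v^{2n}=c\,\det(u,v)^n(uv)^n,\qquad c\ne0 .
\]
Fix pairwise non-proportional $u_1,u_1^\dagger,\dots,u_N,u_N^\dagger$, and let $Y_i=u_i^{2n}+(u_i^\dagger)^{2n}$. The products of two of these forms, squares included, have distinct logarithmic derivatives at a generic point. Their $n$-th powers are therefore independent for large $n$, as the leading term in $n$ of the Wronskian is a Vandermonde determinant. The $Y_i$ and $Y_i\star Y_j$ are nonzero combinations of disjoint sets of these powers.
\end{proof}

\subsection{A model attractor}\label{sec:model}

We fix a compact set $\Nc_0$ with smooth boundary in a Euclidean space with coordinates $\xi=(\xi_1,\xi_2,\dots)$, and a smooth vector field $\ff$ pointing strictly into $\Nc_0$, with flow $\varphi^s$. We require smooth maps $\vartheta:\Nc_0\to\R/\Z$ and $\theta:\Sigma=\{\vartheta=0\}\to\R/\Z$, a smooth one-form $\varpi$, and $C_1\ge3$ such that:
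\begin{itemize}
\item[(M1)] $d\vartheta(\ff)=1$; on $\Sigma$, $\theta\circ\varphi^1=20\,\theta$ and $\big|\int_0^1\xi_1\circ\varphi^s\,ds-\cos2\pi\theta\big|\le0.01$;
\item[(M2)] $(\varphi^s)^*\varpi=20^s\varpi$, $\varpi(\ff)=0$, $\varpi|_\Sigma=d\theta$, and $C_1^{-1}\le|\varpi|\le C_1$;
\item[(M3)] $|D\varphi^sv|\le C_1(20^s|\varpi(v)|+|v|)$ for all $s\ge0$.
\end{itemize}
To obtain these, suspend the solenoid map $(\theta,z)\mapsto(20\theta,\frac z{100}+\frac12e^{2\pi i\theta})$ with roof function $1$. Let $\vartheta\in[0,1)$ be the height and $\varpi=20^\vartheta d\theta$. Embed a neighborhood of the attractor in Euclidean space, taking for $\xi_1$ the product of $\cos2\pi\theta$ with a bump function of $\vartheta$ of integral one. Lift the vector field to a thin tubular neighborhood so that the fibers are strongly contracted, and pull back $\vartheta,\theta,\varpi$. Let $\Nc_0$ be a small sublevel set of a Lyapunov function.

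Fix also $s_*$ so that $\Lambda:=20^{s_*}\ge100\,C_1^2$.

\section{Preparation: stress laws and neutral modes}

A \emph{stress law} is a smooth, compactly supported field $\gamma(x)$ of linear maps from $\R^3$ to symmetric matrices. It assigns to a velocity field $v$ the stress $\gamma v$. We show first that a steady background flow can imitate any stress law, and then design the law we need.

\subsection{Stress laws from steady stirring}

\begin{prop}\label{prop:aka}
Let $\gamma$ be a stress law and $\delta_0>0$. There are a divergence-free $U\in C_c^\infty(\R^3;\R^3)$ and causal linear operators $\Cc:L^\infty\Zc\to L^\infty\Yc$, $\Rc:L^\infty\Zc\to L^\infty\Zc$ of norm at most $\delta_0$, such that for every $F$ the field $w=\Tc F+\Cc F$ is divergence-free and satisfies
\begin{equation}\label{eq:aka}
(\partial_t-\Delta)w+\PP\dv(U\otimes w+w\otimes U)=\PP\dv(F-\gamma\Tc F-\Rc F).
\end{equation}
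The operators commute with time translations. Their values are continuous in $(t,x)$ and supported in a fixed ball.
\end{prop}

\begin{proof}
{\it Step 1: the cell problem.} Let $U_0(z)=\sum U_ke^{ik\cdot z}$ be a real, divergence-free trigonometric polynomial with mean zero. The steady Stokes flow produced by a stress $Me^{ik\cdot z}$ is $i|k|^{-2}(P_kMk)e^{ik\cdot z}$, where $P_k$ is the projection to $k^\perp$. For $v\in\R^3$ put $W_0=v$ and, for $j=1,2,3$,
\[
S_j=-(U_0\otimes W_{j-1}+W_{j-1}\otimes U_0),\qquad W_j=\text{the Stokes flow produced by }S_j-\langle S_j\rangle,
\]
where $\langle S_j\rangle$ is the mean. The coefficients of $W_1$ are $-i(v\cdot k)|k|^{-2}U_k$. The contributions of $k$ and $-k$ to $\langle S_2\rangle$ cancel, so $\langle S_1\rangle=\langle S_2\rangle=0$.

Consider the planar flow $U_0=(-\partial_2\Psi,\partial_1\Psi,0)$ with
\[
\Psi=2b_1\cos z_1+2b_2\cos z_2+2b_3\sin(z_1+z_2).
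\]
Then $W_1,W_2$ are planar. With $\{g,h\}=\partial_1g\,\partial_2h-\partial_2g\,\partial_1h$, their stream functions satisfy
\[
\Delta\psi_1=v\cdot\nabla\Psi,\qquad \Delta^2\psi_2=\{\Psi,\Delta\psi_1\}+\{\psi_1,\Delta\Psi\}.
\]
Expanding the brackets, the part of $\psi_2$ with the same wave vectors as $\Psi$ is
\[
(v_2-v_1)(b_2b_3\cos z_1+b_1b_3\cos z_2).
\]
Hence
\begin{equation}\label{eq:triad}
\langle S_3\rangle=2b_1b_2b_3\,(v_1-v_2)\,(I-e_3\otimes e_3).
\end{equation}

Modulo multiples of $I$, the rotated copies of \eqref{eq:triad} span all linear maps from $\R^3$ to symmetric matrices. Indeed, an element of their annihilator is a linear map $S$ into traceless symmetric matrices with $e\cdot S(a)e=0$ whenever $a\cdot e=0$. Then $e\cdot S(a)e=(a\cdot e)(c\cdot e)$ for some vector $c$, and tracelessness gives $c=0$.

Choose finitely many rotated copies that form a basis, and add the corresponding flows after multiplying the wave vectors of the $j$-th by $10^j$. This rescales \eqref{eq:triad} by a positive factor. It also ensures that two or three wave vectors sum to zero only if they belong to the same copy. In each copy let $b_1=b_2$ be a cutoff equal to $1$ on the support of $\gamma$. We can then choose $b_3=b_3(x)\in C_c^\infty$ so that the resulting $U_0(x,z)$ has $\langle S_3\rangle=\gamma(x)v$ modulo $I$.

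\smallskip
{\it Step 2: correctors.} Let $\e>0$ be small and $\delta=\e^{1/3}$. Writing each mode as a curl, we get a divergence-free
\[
U=\delta^{-2}U_0(x,x/\e)+O(\delta)
\]
with fixed compact support. Let $\|F\|=1$ and $v=\Tc F$. Let $\tilde v$ be $v$ mollified at scale $\e$ in space and $\e^2$ in time, using past times only. By Lemma \ref{lem:oseen}(c), $v-\tilde v$ and all $\e^{i+2j}\nabla^i\partial_t^j\tilde v$ with $i+j>0$ are $O(\e^{5/6})$. From now on $S_j,W_j$ are evaluated at $v=\tilde v(t,x)$ and $z=x/\e$.

For a nonconstant mode $Me^{ik\cdot x/\e}$ of $S_j$, let $b\perp k$ solve $k\times b=|k|^{-2}P_kMk$, and put $c=\curl(\e^2be^{ik\cdot x/\e})$. Then $c$ equals $\e$ times the corresponding mode of $W_j$, up to $O(\e^{11/6})$. Also $\partial_tc$ is the divergence of a stress of size $O(\e^{5/6})$, and
\[
-\nabla c=|k|^{-2}(P_kMk)\otimes k\;e^{ik\cdot x/\e}+O(\e^{5/6}).
\]
The matrix $M'=M-|k|^{-2}(P_kMk)\otimes k-|k|^{-2}(k\cdot Mk)I$ annihilates $k$. So each row of $M'e^{ik\cdot x/\e}$ is a curl up to $O(\e^{5/6})$. It follows that
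\[
(\partial_t-\Delta)c=\PP\dv\big(Me^{ik\cdot x/\e}+O(\e^{5/6})\big).
\]

Let $\Cc F$ be the sum of $\delta^{j-3}c$ over all nonconstant modes of $S_1,S_2,S_3$. Then $\Cc F=\sum_{j=1}^3\delta^jW_j+O(\delta\e^{5/6})$. Since $\delta^{-2}\e^{5/6}=\e^{1/6}$, we obtain
\begin{align*}
(\partial_t-\Delta)\Cc F&=\PP\dv\Big(\sum_j\delta^{j-3}S_j-\gamma v+O(\e^{1/6})\Big),\\
U\otimes w+w\otimes U&=-\sum_j\delta^{j-3}S_j+O(\e^{1/6}).
\end{align*}
All errors are linear and causal in $F$, continuous, and supported in a fixed ball. Collect them in $-\Rc F$ and take $\e$ small.
\end{proof}

\subsection{A marginally stable law}

Write $r=|x|$ and $e_r=x/r$. For $Y\in H_l$ and a function $\psi(r)$, the associated poloidal field is
\[
\Pol(\psi,Y)=\curl\curl(\psi Yx)=l(l+1)\frac\psi r\,Ye_r+\frac{(r\psi)'}r\,\nabla_SY .
\]
For a stress law $\alpha$, put $A(\la)=I-\alpha T_\la$. By Lemma \ref{lem:oseen}, this is a compact perturbation of the identity on (complexified) $\Zc$, and $A'(0)=\int_0^\infty t\,\alpha O_t\,dt$ exists.

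\begin{prop}\label{prop:shell}
For every large $n$ there are a stress law $\alpha$, supported in $\frac12<r<2$, and functions $\psi,\chi$ with the following properties. For $Y\in H_n$ write
\[
w_Y=\Pol(\psi,Y),\qquad w_Y^*=\Pol(\chi,Y),\qquad [F,Y]=-\int F:\nabla w_Y^* .
\]
\begin{itemize}
\item[(a)] $A(\la)$ is invertible for $\Re\la\ge0$, $\la\ne0$. The map $Y\mapsto e_Y=\alpha w_Y$ is an isomorphism of $H_n$ onto $E=\ker A(0)$, and $T_0e_Y=w_Y$. Moreover $[A(0)F,Y]=0$ for all $F\in\Zc$.
\item[(b)] $[A'(0)e_Y,Y']=c_1\int_{S^2}YY'$ and $[w_Y\otimes w_Y,Y']=c_2\int_{S^2}Y^2Y'$, with $c_1,c_2\ne0$.
\item[(c)] For $r>2$, each of $\psi,\chi$ is a nonzero combination of $r^{1-n}$ and $r^{-1-n}$.
\end{itemize}
\end{prop}

\begin{proof}
We take $\alpha w=-r\,a(r)(w\cdot e_r)\,e_r\otimes e_r$, with $a$ concentrated on two nearby spheres.

\smallskip
{\it Step 1: reduction to an integral equation.} Let $\Delta_l=r^{-2}\partial_rr^2\partial_r-l(l+1)r^{-2}$. Let $G_\la$ and $\Gamma_\la$ be the kernels of $(\la-\Delta_l)^{-1}$ and $(-\Delta_l)^{-1}(\la-\Delta_l)^{-1}$ with respect to $\rho^2d\rho$. They are symmetric, and for $r\le\rho$,
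\begin{equation}\label{eq:green}
G_0=\frac{r^l\rho^{-l-1}}{2l+1},\qquad
\Gamma_0=\frac1{2(2l+1)}\Big(\frac{r^l\rho^{1-l}}{2l-1}-\frac{r^{l+2}\rho^{-l-1}}{2l+3}\Big).
\end{equation}
An element of $\ker A(\la)$ is of the form $\alpha w$ with $w=T_\la\alpha w$. The law $\alpha$ sees only the poloidal components $\Pol(\psi,Y)$ of $w$, of degrees $l\ge1$. Testing the Stokes equation against $\Pol(\chi,Y)$ gives
\[
\int(\Delta_l^2\psi-\la\Delta_l\psi)\chi\,r^2dr=l(l+1)\int a\psi\,D\chi\,dr,\qquad D=r\partial_r-1 .
\]
So the kernel of $A(\la)$ is described by the equations
\begin{equation}\label{eq:int}
\psi(r)=\int\kappa(r,\rho)\psi(\rho)a(\rho)\,d\rho,\qquad \kappa=l(l+1)D_\rho\Gamma_\la .
\end{equation}
At $\la=0$ the adjoint equation is
\begin{equation}\label{eq:adj}
\chi(\rho)=l(l+1)\int\Gamma_0(r,\rho)D\chi(r)a(r)\,dr .
\end{equation}
It is equivalent to the transpose of \eqref{eq:int} for $D\chi$, and it says that $[\alpha T_0F,Y]=[F,Y]$ for all $F$.

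\smallskip
{\it Step 2: uniform bounds.} For $r,\rho\in[\frac12,2]$, $l\ge1$, $\Re\la\ge0$ and $z=|\log(r/\rho)|$, we claim
\begin{equation}\label{eq:kbounds}
|\kappa|\lesssim(1+lz)e^{-lz},\qquad|\nabla\kappa|\lesssim l,\qquad|\kappa|\lesssim l|\la|^{-1/2},\qquad|\kappa(r,r)|\lesssim l^{-1}.
\end{equation}
Positivity of the heat kernel gives $|G_\la|\le G_0$, and $|D_\rho G_0|\le(l+2)G_0$. Hence $|\kappa|\lesssim l^3\Gamma_0$, which is the first bound. The equation $-\Delta_l\Gamma_\la=G_\la$ then bounds $\partial_\rho\kappa$.

Next write $\Gamma_\la(r,\rho)=\langle\mathsf M_\la G_0(r,\cdot),G_0(\rho,\cdot)\rangle$ with $\mathsf M_\la=-\Delta_l(\la-\Delta_l)^{-1}$. By the spectral theorem, $\mathsf M_\la$ and $\la\partial_\la\mathsf M_\la$ are contractions, and $\|\mathsf M_\la G_0(r,\cdot)\|^2\le G_0(r,r)/|\la|$. Since $\|G_0(r,\cdot)\|^2\lesssim l^{-3}$ and $\|\partial_rG_0(r,\cdot)\|^2\lesssim l^{-1}$, we get the bound on $\partial_r\kappa$ and the third bound.

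Finally, scaling gives $\Gamma_\la(r,r)=r\,g(\la r^2)$, where $g(\la)=\Gamma_\la(1,1)$. By symmetry,
\[
\kappa(r,r)=l(l+1)\,r\big(\la r^2g'(\la r^2)-\tfrac12g(\la r^2)\big).
\]
Both $|g|$ and $|\la g'|$ are at most $g(0)\lesssim l^{-3}$, which gives the last bound.

\smallskip
{\it Step 3: the flat limit.} Substitute $r=e^{y/n}$, $\rho=e^{y'/n}$, $l=nk$, $\la=n^2\mu$, and allow real $l$. Put $k_\mu=\sqrt{k^2+\mu}$, so that $\Re k_\mu\ge k$. The function $nG_\la$ is dominated by $nG_0$ and solves an ODE in $y$ whose coefficients converge. It therefore tends to $e^{-k_\mu|y-y'|}/2k_\mu$ as $n\to\infty$. By dominated convergence,
\[
\kappa\to\operatorname{sgn}(y-y')\,h_{k,\mu}(|y-y'|),\qquad h_{k,\mu}(d)=k^2\,\frac{e^{-kd}-e^{-k_\mu d}}{2\mu},\qquad h_{k,0}(d)=\tfrac14kd\,e^{-kd}.
\]
The convergence is locally uniform in $y,y'$, $k>0$ and $\Re\mu\ge0$. It holds also for $\partial_\mu\kappa$, by the resolvent identity. At $\mu=0$ it holds for derivatives in $k$, by \eqref{eq:green}. Observe that $\partial_\mu h<0$ at $\mu=0$, and that
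\begin{equation}\label{eq:h}
|h_{k,\mu}(d)|\le\frac{k^2d\,e^{-kd}}{2|k_\mu+k|}\le\frac1{4e},
\end{equation}
the second inequality being strict unless $kd=1$ and $\mu=0$.

\smallskip
{\it Step 4: the choice of $a$.} Let $\phi_n$ be the average, over $n<j\le2n$, of smooth probability densities supported in $(4^{-j},2\cdot4^{-j})$. Two samples of $\phi_n$ drawn from intervals $j<j'$ are at distance comparable to $4^{-j}$. So for independent samples $y,y'$ and fixed $R$,
\begin{equation}\label{eq:spread}
\sup_{k>0}\ \operatorname{Prob}\big(R^{-1}\le k|y-y'|\le R\big)\to0\qquad(n\to\infty).
\end{equation}
For $(B,d)$ near $(4e,1)$, define $a$ by
\[
a(r)\,dr=B\big(\phi_n(y-\tfrac d2)-\phi_n(y+\tfrac d2)\big)\,dy .
\]
Let $\Dc_n(k,\mu)$ be the Fredholm determinant of \eqref{eq:int}. By Step 3, $\Dc_n\to1-B^2h_{k,\mu}(d)^2$, with the derivatives mentioned there. In the limit, the map $(B,d)\mapsto(\Dc,\partial_k\Dc)|_{k=1,\mu=0}$ has a nondegenerate zero at $(4e,1)$. By degree theory we may choose $(B,d)=(B_n,d_n)\to(4e,1)$ with
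\[
\Dc_n(1,0)=\partial_k\Dc_n(1,0)=0 .
\]

We claim that for large $n$, \eqref{eq:int} has a nonzero solution only when $(k,\mu)=(1,0)$. There are four regimes.
\begin{itemize}
\item For small $k$, \eqref{eq:kbounds} shows that $\kappa$ is bounded and constant up to $O(k)$ on the support of $a$. As $\int a\,dr=0$, the square of the integral operator has norm $O(k)$.
\item For large $k$, \eqref{eq:kbounds} shows that $\kappa$ is small unless $R^{-1}\le k|y-y'|\le R$, with $R$ a large constant. This excludes points on different shells. By \eqref{eq:spread}, the Hilbert--Schmidt norm on $L^2(|a|\,dr)$ is less than $1$.
\item For $k$ in the remaining compact range and $|\mu|$ large, $\kappa$ is small by the third bound in \eqref{eq:kbounds}.
\item For $(k,\mu)$ in a compact set, \eqref{eq:h} gives $\Dc_n\ne0$ outside any fixed small neighborhood of $(1,0)$. Inside it, $\partial_k^2\Dc_n(k,0)>0$, so $\Dc_n(k,0)>0$ for $k\ne1$. Also $|\Dc_n(k,\mu)-\Dc_n(k,0)-c\mu|\le\frac c2|\mu|$ for a constant $c>0$. Since $|\Dc_n(k,0)+c\mu|\ge c|\mu|$ for $\Re\mu\ge0$, the only zero is $(1,0)$.
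\end{itemize}

\smallskip
{\it Step 5: the neutral modes.} Let $l=n$ and $\la=0$. Solutions of \eqref{eq:int} and of its transpose, normalized on the support of $a$, are equicontinuous in $y$. Their limits solve $2\times2$ systems at $y=\pm\frac12$ with one-dimensional solution spaces. So for large $n$, \eqref{eq:int} and \eqref{eq:adj} each have a one-dimensional solution space, and (a) follows.

After normalization, the measures $\psi a\,dr$ and $(D\chi)a\,dr$ converge to $\delta_{-1/2}+\delta_{1/2}$ and $\delta_{-1/2}-\delta_{1/2}$. The constant $c_1$ is a nonzero multiple of the pairing of $\partial_\mu\kappa$ with these measures. This pairing tends to $-2\partial_\mu h_{1,0}(1)\ne0$.

By \eqref{eq:green}, suitable multiples of $\psi$ and $\chi$ converge to
\begin{align*}
\psi_\infty&=(y+\tfrac12)e^{-|y+1/2|}+(y-\tfrac12)e^{-|y-1/2|},\\
\chi_\infty&=(1+|y+\tfrac12|)e^{-|y+1/2|}-(1+|y-\tfrac12|)e^{-|y-1/2|}.
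\end{align*}
The first two $y$-derivatives converge away from $\pm\frac12$, and everything is dominated by $Ce^{-|y|/2}$. Since neither limit vanishes identically on $y>\frac12$, (c) follows from \eqref{eq:green}.

It remains to compute $c_2$. We have $[w\otimes w,Y']=\int(\curl w\times w)\cdot w^*_{Y'}$ and $\curl w_Y=(\Delta_n\psi)\,e_r\times\nabla_SY$. On the sphere,
\[
\int Y\,\nabla_SY\cdot\nabla_SY'=\int Y'|\nabla_SY|^2=\frac{n(n+1)}2\int Y^2Y'.
\]
Hence $c_2=\frac12n^2(n+1)^2\int\Delta_n\psi\,(\psi\chi'-\psi'\chi)\,r\,dr$. It suffices to show that
\[
\int_\R(\psi_\infty''-\psi_\infty)(\psi_\infty\chi_\infty'-\psi_\infty'\chi_\infty)\,dy\ne0 .
\]
The integrand is even. It equals $8e^{-3/2}\sinh y\,(\sinh2y-2y)$ on $(0,\frac12)$, and $-8\cosh\frac12\,(\sinh1-1)e^{-3y}$ on $(\frac12,\infty)$. Its integral over $(0,\infty)$ is thus at most
\[
e^{-3/2}(\sinh1-1)\big(4\sinh\tfrac12-\tfrac83\cosh\tfrac12\big)<0 .\qedhere
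\]
\end{proof}

\subsection{The reduced vector field}

Let $\alpha$ be as in Proposition \ref{prop:shell}. Fix a bounded projection $\Pi:\Zc\to E$ that depends only on the values of a stress in $r\le2$. Put
\[
\tilde A(\la)=A(\la)(I+\la^{-1}\Pi),\qquad\tilde A(0)=A(0)+A'(0)\Pi .
\]
These operators are invertible for all $\Re\la\ge0$. For $\la\ne0$ this is clear. If $\tilde A(0)F=0$, then applying $[\,\cdot\,,Y]$ gives $\Pi F=0$, so $F\in E$ and $F=0$; and $\tilde A(0)$ is Fredholm of index zero.

Given a stress law $\beta$ and a stress $F_0\in C_c^\infty$, define for $X\in E$
\[
V_0(X)=\tilde A(0)^{-1}\big(\beta T_0X+F_0-T_0X\otimes T_0X\big),\qquad\Ff(X)=\Pi V_0(X).
\]
The quadratic vector field $\Ff$ will govern the slow dynamics.

\begin{lem}\label{lem:free}
Under $E\cong H_n$, the quadratic part $Q$ of $\Ff$ is a nonzero multiple of $Y\mapsto Y\star Y$. The constant term of $\Ff$ can be prescribed arbitrarily by the choice of $F_0$. The linear parts of $\Ff$ and of $\mm\circ V_0$ can be prescribed arbitrarily and simultaneously by the choice of $\beta$.
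\end{lem}

\begin{proof}
If $\Pi\tilde A(0)^{-1}F=e_Y$, then $c_1\int YY'=[F,Y']$ for all $Y'$. With Proposition \ref{prop:shell}(b), this identifies $Q$.

For $F$ supported in $r>3$ we have $\tilde A(0)^{-1}F=F+\tilde A(0)^{-1}\alpha T_0F$. Hence $\mm(\tilde A(0)^{-1}F)=\int F:S$, where $S(x)$ is continuous and tends to $\operatorname{diag}(-1,1,0)$ at infinity. Suppose that laws $\beta$ supported in $r>3$ do not give all pairs of linear parts. Then there is a nontrivial relation
\[
\sum c_{ij}\,w_{Y_i}\otimes(\nabla w^*_{Y_j})^{\rm sym}+w_{Y}\otimes S^{\rm sym}=0\qquad\text{on }r>3 .
\]
The $L^2$ norm of $w_Y$ on a sphere of given radius depends only on $\|Y\|$, and $\nabla w_{Y_j}^*\to0$ at infinity. So $Y=0$.

Now take the $e_r\otimes e_r$ component of the second factor, and the radial and tangential components of the first. By Proposition \ref{prop:shell}(c), the functions $\psi$, $(r\psi)'$ and $(\chi/r)'$ are nonzero for large $r$. Lemma \ref{lem:harm}(a) gives $c_{ij}=0$, a contradiction. Finally, stresses $F_0$ of the form $\beta w_Y$ give every constant term.
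\end{proof}

\begin{prop}\label{prop:realize}
Given $\e_0>0$, one can choose $n,\alpha,\beta,F_0$, polynomial coordinates $(\xi,\zeta)$ on $E$, and a set $\Nc=\Nc_0\times\{|\zeta|\le r_1\}$ containing $X=0$ in its interior, so that the following hold on $\Nc$. We use the norm $|v|=\max\{|v_\xi|,|v_\zeta|\}$.
\begin{itemize}
\item[(a)] $\Ff$ points strictly into $\Nc$, and its $\xi$-component is within $\e_0$ of $\ff(\xi)$.
\item[(b)] For $0\le s\le s_*$, the derivative of the time-$s$ map of $\Ff$ sends $v$ to a vector whose $\xi$-component is within $\e_0|v|$ of $D\varphi^sv_\xi$ and whose $\zeta$-component has norm at most $2|v|$.
\item[(c)] There are $m_1>0$ and $m_2\in\R$ with $|m_1^{-1}(\mm(V_0(X))-m_2)-\xi_1|\le\e_0$.
\end{itemize}
\end{prop}

\begin{proof}
Approximate $\ff$ in $C^1(\Nc_0)$ by a polynomial field $P(\xi)=p_0+\sum p_\nu\xi^\nu$, where $\nu$ ranges over all $N$ multi-indices with $1\le|\nu|\le\deg P$. Introduce variables $x_\nu$, those with $|\nu|=1$ being the $\xi_i$. For $|\nu|\ge2$ introduce also $y_\nu$, and fix a splitting $\nu=\nu'+\nu''$ into nonzero multi-indices.

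Take $n$ even and large. Lemmas \ref{lem:harm}(b) and \ref{lem:free} give $e_\nu\in E$ which, together with the coefficients of the polynomial $Q(\sum x_\nu e_\nu)$, are linearly independent. Let $f_\nu$ be the coefficient of $x_{\nu'}x_{\nu''}$. Choose a complement to the span of all $e_\nu,f_\nu$ that contains the other coefficients, and let $z$ range over it. For small $\e>0$ write
\[
X=X_0+\e^2\sum x_\nu e_\nu+\e^4\Big(\e\sum y_\nu f_\nu+z\Big).
\]
The term $Q(X-X_0)$ contributes $\e^{-1}x_{\nu'}x_{\nu''}$ to $y_\nu'$, a fixed polynomial to $z'$, and terms of size $O(\e)$. As the affine part of $\Ff$ is free, for any $X_0$ we can arrange that $X'=\Ff(X)$ reads
\begin{gather*}
\xi'=p_0+\sum p_\nu x_\nu+O(\e),\qquad \e z'=-z+O(\e),\\
\e y_\nu'=-y_\nu+x_{\nu'}x_{\nu''}+O(\e),\qquad\e x_\nu'=-x_\nu+y_\nu+O(\e)\qquad(|\nu|\ge2).
\end{gather*}
The errors are measured in $C^1$ on bounded sets.

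Let $\zeta=(y_\nu-\xi^\nu,\,x_\nu-\xi^\nu,\,z)_{|\nu|\ge2}$. Then
\[
\xi'=P(\xi)+(\text{a linear function of }\zeta)+O(\e),\qquad \e\zeta'=-\zeta+\mathsf n(\xi,\zeta)+O(\e),
\]
where $\mathsf n(\xi,0)=0$ and $\partial_\zeta\mathsf n$ is strictly triangular. Choose a weighted Euclidean norm in which $|\partial_\zeta\mathsf n(\xi,0)|\le\frac14$ on $\Nc_0$, and let $r_1$ be a large fixed multiple of $\e$. Then (a) holds if $P$ is close to $\ff$ and $\e$ is small.

On $\Nc$ the variational equation gives $|v_\zeta|'\le-|v_\zeta|/2\e+O(|v|)$. So for $s\le s_*$,
\[
|v_\zeta(s)|\le\big(e^{-s/2\e}+O(\e)\big)|v(0)|,
\]
and $v_\xi$ follows the variational equation of $P$ up to $O(\e)|v(0)|$. This proves (b). Choose $X_0$ so that $X=0$ is interior to $\Nc$.

For (c), note that $\xi_1$ is affine in $X$. The constant and quadratic parts of $\mm\circ V_0$ do not depend on $\beta$. By Lemma \ref{lem:free}, we may take its linear part to be that of $m_1\xi_1$ with $m_1$ as large as we please, without changing $\Ff$.
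\end{proof}

\section{Memory and dimension}

This section is independent of Section 3. For $S>0$ let
\[
\phi_S=S^{-7/2}\curl\big(x_1x_2\,e^{-|x|^2/4S}e_3\big).
\]
These fields are divergence-free, $e^{s\Delta}\phi_S=\phi_{S+s}$, and $\|\phi_S\|_{L^2}=cS^{-9/4}$.

\begin{defn}
A pair $(u,m)\in L^2(\R^3)\times L^\infty(0,\infty)$ is a \emph{$C_0$-record} if $\|m\|_\infty\le C_0$ and
\[
\Big|\langle u,\phi_S\rangle-\int_0^\infty(S+s)^{-7/2}m(s)\,ds\Big|\le C_0S^{-11/4}\qquad\text{for all }S\ge1 .
\]
\end{defn}

The set of $C_0$-records is closed under $L^2$ convergence of $u$ together with weak-$*$ convergence of $m$.

\begin{lem}\label{lem:record}
Let $F\in L^\infty\Zc$, and let $u(t)-\Tc F(t)$ be uniformly bounded and supported in a fixed ball. Then there is $C_0$ such that $\big(u(t),\,s\mapsto\mm(F(t-s))\big)$ is a $C_0$-record for every $t$.
\end{lem}

\begin{proof}
We have $\langle\Tc F(t),\phi_S\rangle=-\int_0^\infty\!\int F(t-s):\nabla\phi_{S+s}\,dx\,ds$, and
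\[
S^{7/2}\nabla\phi_S=\operatorname{diag}(1,-1,0)+O(\min\{1,|x|^2/S\}).
\]
Since $\int\langle x\rangle^{-7/2}\min\{1,|x|^2/S\}\,dx\lesssim S^{-1/4}$, the error is $O(S^{-11/4})$. The compactly supported part of $u$ contributes $O(S^{-7/2})$.
\end{proof}

\noindent
{\bf Theorem A.} {\it Let $K\subset L^2(\R^3)$, let $C_0,c_0,L_0>0$, and let $m_*\in\R$. Suppose that for every $\rho\in(1,2)$ and every sequence $\mathbf q=(q_j)_{j\ge0}$ in $\{1,2\}$, there are a $C_0$-record $(u,m)$ with $u\in K$ and times $0=t_0<t_1<\cdots$ such that, with $L_j=L_0\rho^j$,
\begin{itemize}
\item[(i)] $|t_{j+1}-t_j-q_jL_j|\le L_j/10$;
\item[(ii)] $(-1)^j\int_I(m-m_*)\ge c_0|I|-C_0$ for every interval $I\subset[t_j,t_{j+1}]$.
\end{itemize}
Then $\dim_HK=\infty$.}

\medskip
The proof rests on the next lemma. Its point is that the required precision $1/L$ does not depend on the family $\mathcal G$.

\begin{lem}\label{lem:read}
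Let $\mathcal G\subset L^1(0,\infty)$ be compact and $\delta>0$. For all large $L$, any two $C_0$-records with $\|u-u'\|_{L^2}\le1/L$ satisfy
\[
\Big|\int_0^\infty g(s)\,(m-m')(Ls)\,ds\Big|\le\delta\qquad\text{for all }g\in\mathcal G .
\]
\end{lem}

\begin{proof}
Let $g(s)=(b+s)^{-7/2}$ with $b\ge1$. Taking $S=bL$ in the definition of a record shows that the integral is $O(L^{-1/4})$.

These functions span a dense subspace of $L^1$. Indeed, a bounded function annihilating them annihilates $(1+s)^{-7/2-j}$ for all $j\ge0$, by differentiation in $b$. It then vanishes by the Weierstrass theorem in the variable $(1+s)^{-1}$. Since $|m-m'|\le2C_0$, it suffices to approximate $\mathcal G$ by a finite subset of this span.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix $\rho$, and choose a record $(u_{\mathbf q},m_{\mathbf q})$ with its times for each $\mathbf q$. By (i), $t_{j+1}/L_j$ is bounded uniformly in $j$ and $\mathbf q$. Apply Lemma \ref{lem:read} to the indicators of intervals of length $\frac1{10}$ in a bounded range, with $\delta=c_0/10$. Choose $j_0$ so that its conclusion holds for $L\ge L_{j_0}$ and $c_0L_{j_0}>20C_0$.

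Let $i\ge j_0$, and suppose that
\[
\|u_{\mathbf q}-u_{\mathbf q'}\|\le1/L_i,\qquad|t_{j_0}-t'_{j_0}|\le L_{j_0}/10 .
\]
We claim that $q_j=q_j'$ for $j_0\le j\le i$. Assume inductively that $|t_j-t_j'|\le L_j/10$, and suppose $t'_{j+1}>t_{j+1}+L_j/10$. Then $I=[t_{j+1},t_{j+1}+L_j/10]$ lies in both $[t_{j+1},t_{j+2}]$ and $[t_j',t_{j+1}']$. By (ii),
\[
\Big|\int_I(m_{\mathbf q}-m_{\mathbf q'})\Big|\ge\frac{c_0L_j}5-2C_0>\frac{c_0L_j}{10},
\]
contradicting Lemma \ref{lem:read} with $L=L_j$. By symmetry, $|t_{j+1}-t'_{j+1}|\le L_j/10$. The two $j$-th intervals thus differ in length by at most $L_j/5$, and (i) forces $q_j=q'_j$. This proves the claim.

As $t_{j_0}$ has bounded range, a set of diameter at most $1/L_i$ contains points $u_{\mathbf q}$ for at most $C$ different prefixes $(q_0,\dots,q_i)$, with $C$ independent of $i$. So the sequences $\mathbf q$ for which $u_{\mathbf q}$ lies in a given set of small diameter $d$ have outer measure $\lesssim d^{\log2/\log\rho}$ for the fair Bernoulli measure. Summing over a cover of $K$ gives $\dim_HK\ge\log2/\log\rho$. Now let $\rho\to1$.
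\end{proof}

\section{Limit sets of typical solutions}

\subsection{Theorem B and the plan of its proof}

\noindent
{\bf Theorem B.} {\it There are $f,U\in C_c^\infty(\R^3;\R^3)$ with $\dv U=0$, a nonzero divergence-free $g\in\Yc$, and $r_0>0$ such that the following hold on
\[
\mathcal O=\{u_0\in\Yc:\ \dv u_0=0,\ \|u_0-U\|_\Yc<r_0\}.
\]
\begin{itemize}
\item[(a)] For every $u_0\in\mathcal O$, the solution of \eqref{NS} is global, smooth for $t>0$, and bounded in $\Yc$. The set $\omega(u_0)$ is compact, invariant, and bounded in every $H^k$.
\item[(b)] On every line parallel to $g$, Lebesgue-almost every point $u_0\in\mathcal O$ has $\dim_H\omega(u_0)=\infty$.
\end{itemize}}

We show that the solutions follow the model of Sect.\ \ref{sec:model} on a slow time scale, with errors that depend on the entire past. A distortion estimate then shows that almost every solution on a line performs every finite itinerary. Theorem A does the rest.

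Parameters are chosen in the following order. First $\e_0$ is taken small, depending only on the model, and Proposition \ref{prop:realize} is applied. Next $\eta>0$ is taken small. Then $U,\Cc,\Rc$ are given by Proposition \ref{prop:aka} with $\gamma=\alpha+\eta\beta$ and $\delta_0=\eta^2$, and we set
\[
f=\dv(U\otimes U)-\Delta U+\eta^2\dv F_0 .
\]
Finally $r_0=\eta^3/(1+\|U\|_\Yc)$. Below, $o(1)$ refers to $\eta\to0$ and is uniform in time and in the initial data.

\subsection{The slow equation}

Choose $e\in E$ which, as a tangent vector at $X=0$, has $|e|=1$ and $\varpi(e_\xi)\ge C_1^{-1}$. Regard $e$ as a stress constant in time, and put $g=\eta(\Tc+\Cc)e$. This is nonzero for small $\eta$. We solve \eqref{NS} with
\[
u_0=U+\sigma g+h,\qquad\dv h=0,\quad\|h\|_\Yc<r_0,
\]
where $\sigma$ ranges over a small open interval about $0$, independent of $\eta$.

Let $h_t=e^{t\Delta}h$; the heat semigroup is uniformly bounded on $\Yc$. We look for the solution in the form
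\begin{equation}\label{eq:ansatz}
u=U+w,\qquad w=(\Tc+\Cc)F+h_t\qquad(t\ge0),
\end{equation}
with $F=\eta\sigma e$ for $t<0$. By causality $u(0)=u_0$. By \eqref{eq:aka}, $u$ solves \eqref{NS} provided that, for $t\ge0$,
\begin{equation}\label{eq:F}
F-\alpha\Tc F=\eta\beta\Tc F+\eta^2F_0-w\otimes w+\Rc F-U\otimes h_t-h_t\otimes U .
\end{equation}
With $F=\eta W$, the right side is $\eta^2N(W)$, where
\[
N(W)=\beta\Tc W+F_0-\Tc W\otimes\Tc W+N_1(W)
\]
and $N_1$ is a causal polynomial of degree two whose coefficients have norm $O(\eta)$.

Write $W=X+\eta V$, where $X(t)\in E$ and $\dot X=\eta\Pi V$. Let $\mathsf k(s)=\alpha O_s$ and $\mathsf k_1(s)=\int_s^\infty\mathsf k$. Both are integrable by Lemma \ref{lem:oseen}. Since $X=\alpha T_0X$, we have $X-\alpha\Tc X=\mathsf k_1*\dot X$. The left side of \eqref{eq:F} is therefore
\[
\eta^2\big(V-\mathsf k*V+\mathsf k_1*\Pi V\big).
\]
The operator acting on $V$ has symbol $\tilde A(\la)$. By the Paley--Wiener theorem it has a causal inverse $I+\mathsf r*$, with $\mathsf r$ integrable and independent of $\eta$. So it suffices to solve
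\begin{equation}\label{eq:XV}
V=(I+\mathsf r*)\big(1_{t\ge0}\,N(X+\eta V)\big),\qquad\dot X=\eta\Pi V,\qquad X=\sigma e\ \text{ for }t\le0 .
\end{equation}
For $X$ with values in a fixed bounded set and $\eta$ small, the first equation is a contraction in $V$. Its solution is bounded, causal and smooth in $X$, with bounds independent of $\eta$, and is continuous for $t>0$. Picard iteration then solves the second equation as long as $X$ stays in $\Nc$, with smooth dependence on $\sigma$.

We pass to the slow time $\tau=\eta t$. A prime denotes $d/d\tau$, and $\partial$ denotes $\partial/\partial\sigma$. Put
\[
M_1(\tau)=\sup_{\tau'\le\tau}|\partial X(\tau')|,\qquad M_2(\tau)=\sup_{\tau'\le\tau}|\partial^2X(\tau')| .
\]

\begin{lem}\label{lem:slow}
For small $\eta$, $X$ stays in $\Nc$ for all time. For $\tau\ge\eta^{1/2}$ we have $V=V_0(X)+o(1)$ and
\begin{align*}
X'&=\Ff(X)+o(1),\\
(\partial X)'&=D\Ff(X)\partial X+o(1)M_1,\\
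(\partial^2X)'&=D\Ff(X)\partial^2X+o(1)M_2+O(M_1^2).
\end{align*}
For $0<\tau\le\eta^{1/2}$ the same holds with $O(1)$ in place of $o(1)$.
\end{lem}

\begin{proof}
As $V$ is bounded, $X$ is $O(\eta)$-Lipschitz in $t$. Convolving such a bounded function with a fixed integrable kernel multiplies it by the integral of the kernel, up to $o(1)$. Applied to $\Tc$ and to $I+\mathsf r*$, this gives $V=V_0(X)+o(1)$. The cutoff $1_{t\ge0}$ has effect $o(1)$ once $t\ge\eta^{-1/2}$. Before that time $X$ moves by $o(1)$, and afterwards it cannot leave $\Nc$, by Proposition \ref{prop:realize}(a).

Differentiating \eqref{eq:XV} in $\sigma$ and using causality, we get $\|\partial V\|\lesssim M_1(\tau)$ and $\|\partial^2V\|\lesssim M_2(\tau)+M_1(\tau)^2$ up to time $\tau$. The Lipschitz constants in $t$ of $\partial X$ and $\partial^2X$ up to that time are $\eta$ times these bounds. The same replacement of convolutions gives the other two equations.
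\end{proof}

These estimates keep their form under a smooth change of coordinates on $\Nc$. From now on we use the coordinates $(\xi,\zeta)$, also in the definition of $M_1,M_2$.

\subsection{Distortion along lines}

Fix $h$, and let $M_0(\tau)=|\varpi(\partial\xi(\tau))|$. In this subsection $\asymp$ means comparable up to constants independent of $\tau$ and $\sigma$.

\begin{lem}\label{lem:dist}
For $j\ge0$ and $0\le s\le s_*$,
\[
\tfrac12\Lambda\le\frac{M_0((j+1)s_*)}{M_0(js_*)}\le2\Lambda,\qquad M_0(js_*+s)\asymp M_1(js_*+s)\asymp M_0(js_*),
\]
with constants depending only on the model. Moreover, $\sigma\mapsto1/M_0(\tau)$ is Lipschitz, uniformly in $\tau$.
\end{lem}

\begin{proof}
Combine Lemma \ref{lem:slow} and Gronwall's inequality with Proposition \ref{prop:realize}(a),(b) and (M2), (M3). For $\tau\ge0$ and $0\le s\le s_*$ this gives
\begin{align*}
|M_0(\tau+s)-20^sM_0(\tau)|&\le\e_1M_1(\tau),\\
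M_1(\tau+s_*)&\le C_1\big(\Lambda M_0(\tau)+2M_1(\tau)\big),\\
M_2(\tau+s_*)&\le3C_1^2\Lambda M_2(\tau)+CM_1(\tau)^2,
\end{align*}
where $\e_1$ is as small as we like if $\e_0$ and then $\eta$ are small.

By the choice of $e$, $M_1\le2C_1M_0$ at $\tau=0$. Since $\Lambda\ge100C_1^2$, the first two inequalities propagate this to all $\tau=js_*$, and give the displayed assertions. By the third, the numbers $b_j=M_2(js_*)/M_0(js_*)^2$ satisfy
\[
b_{j+1}\le12C_1^2\Lambda^{-1}b_j+C',
\]
so they are bounded. Hence $|\partial M_0|\lesssim M_2+M_1^2\lesssim M_0^2$, which is the last assertion.
\end{proof}

Lift $\vartheta(\xi(\tau))$ to a real function, continuous in $(\tau,\sigma)$. For large integers $i$, let $\tau_i(\sigma)$ be the time at which it equals $i$, and let $\theta_i(\sigma)=\theta(\xi(\tau_i))$. We call $[\tau_i,\tau_{i+1}]$ the $i$-th \emph{turn}. By (M1), Proposition \ref{prop:realize}(a) and Lemma \ref{lem:slow}, we may assume
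\begin{equation}\label{eq:turn}
|\tau_{i+1}-\tau_i-1|\le0.02,\qquad\operatorname{dist}(\theta_{i+1},20\theta_i)\le0.02,\qquad\Big|\int_{\tau_i}^{\tau_{i+1}}\xi_1\,d\tau-\cos2\pi\theta_i\Big|\le0.02 .
\end{equation}
A turn has \emph{type} $b\in\{0,1\}$ if $\theta_i$ is within $\frac1{10}$ of $b/2$. Some turns have no type.

\begin{prop}\label{prop:words}
For almost every $\sigma$, every finite word in $\{0,1\}$ occurs infinitely often as the sequence of types of consecutive turns.
\end{prop}

\begin{proof}
Implicit differentiation gives $|\partial\tau_i|\lesssim M_1(\tau_i)$ and $\partial\theta_i=\varpi(\partial\xi+\xi'\,\partial\tau_i)$. Since $\varpi(\ff)=0$, the number $\varpi(\xi')$ is small. So Lemma \ref{lem:dist} gives
\begin{equation}\label{eq:theta}
|\partial\theta_i|\asymp M_0(\tau_i).
\end{equation}

Fix a word of length $p$ and a parameter $\sigma_0$. For large $i$ let $M$ be the value of $M_0(\tau_i)$ at $\sigma_0$, and let $J$ be the interval of radius $c/M$ about $\sigma_0$. If the constant $c$ is small, Lemma \ref{lem:dist} gives $M_0(\tau)\asymp M$ for all $\sigma\in J$ and $|\tau-\tau_i(\sigma_0)|\le1$. Decreasing $c$, we may also assume that $\tau_i$ varies by less than $1$ on $J$. By \eqref{eq:theta} and the growth bounds in Lemma \ref{lem:dist}, there is $C>1$ with
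\[
C^{-1}2^jM\le|\partial\theta_{i+j}|\le C^{j+1}M\qquad\text{on }J,\quad j\ge0 .
\]
So for some $j_1$ independent of $i$, $\theta_{i+j_1}$ winds at least twice around the circle on $J$.

Let $I_b$ be the arc of radius $\frac1{20}$ about $b/2$. Suppose an angle $\theta_{i'}$ crosses $I_0$ or $I_1$ on some parameter interval. By \eqref{eq:turn}, the lift of $\theta_{i'+1}$ then varies by more than $1.9$ there, so it crosses each of $I_0,I_1$ on a subinterval. By induction there is $\sigma_1\in J$ at which $\theta_{i+j_1},\dots,\theta_{i+j_1+p-1}$ lie in the arcs prescribed by the word. By the upper bound on the derivatives, these $p$ turns have the prescribed types on a subinterval of $J$ of length at least $c_p|J|$, with $c_p>0$ independent of $i$.

As $i\to\infty$, $J$ shrinks to $\sigma_0$. So the Borel set of $\sigma$ for which the word does not occur after a given turn has no Lebesgue density point. It is therefore null, and there are countably many such sets.
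\end{proof}

\subsection{Proof of Theorem B}

By Lemma \ref{lem:slow}, \eqref{eq:ansatz} defines a global mild solution that is bounded in $\Yc\subset L^2\cap L^\infty$. By standard theory \cite{LR}, it is the unique Leray solution with its initial value, it is smooth for $t>0$, and it is bounded in every $H^k$ for $t\ge1$. Together with the uniform decay in $x$, this makes the orbit precompact in $L^2$. Uniformly bounded solutions depend continuously on their data in $L^2$, so $\omega(u_0)$ is invariant. This proves (a).

For (b), it suffices to show that $\dim_H\omega(u_0)=\infty$ whenever $u_0=U+\sigma g+h$ with $\sigma$ as in Proposition \ref{prop:words}. Indeed, countably many such segments cover the intersection of $\mathcal O$ with a line parallel to $g$.

The functional $\mm$ vanishes on $E$, since harmonics of degree $n>2$ are orthogonal to the entries of $e_r\otimes e_r$. Hence $\mm(F)=\eta^2\mm(V)$. Put $m_*=\eta^2m_2$. By Lemma \ref{lem:slow} and Proposition \ref{prop:realize}(c),
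\[
\Big|\frac{\mm(F)-m_*}{\eta^2m_1}-\xi_1\Big|\le0.01\qquad\text{for }\tau\ge1 .
\]
Since $\cos(\pi/5)>0.8$, \eqref{eq:turn} shows that on each turn of type $b$,
\begin{equation}\label{eq:sign}
(-1)^b\int(\mm(F)-m_*)\,dt\ge\tfrac34\,\eta\,m_1 .
\end{equation}

Let $\rho\in(1,2)$ and a sequence $\mathbf q$ be given. By Proposition \ref{prop:words}, there are times $s_i\to\infty$, each the end of a turn, with the following property. Read backward from $s_i$, the turns begin with runs numbered $j=0,\dots,i$, and the $j$-th run consists of $\lceil100q_j\rho^j\rceil$ turns of type $j\bmod2$.

Pass to a subsequence along which $u(s_i)$ converges in $L^2$ to some $u\in\omega(u_0)$, the functions $\mm(F(s_i-\cdot))$ converge weak-$*$ to some $m$, and the duration of each run converges. Since $h_t\to0$ in $L^2$, Lemma \ref{lem:record} shows that $(u,m)$ is a $C_0$-record, with $C_0$ independent of $\rho$ and $\mathbf q$. Let $t_{j+1}-t_j$ be the limiting duration of the $j$-th run.

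Condition (i) of Theorem A holds with $L_0=100/\eta$, by \eqref{eq:turn}. Condition (ii) follows from \eqref{eq:sign} after increasing $C_0$, because an interval inside a run consists of whole turns and at most two partial ones. Theorem A gives $\dim_H\omega(u_0)=\infty$. \qed

\begin{rmk}
The force in Theorem B is large and oscillates rapidly in space, and we make no claim about generic forces. Theorem A and Lemma \ref{lem:record} do not depend on its special form.
\end{rmk}

\end{document}
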